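# A Riemann–Hilbert correspondence for constructible $p$-torsion sheaves on rigid spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify Zariski-constructible $\mathbb F_p$-complexes on a $p$-adic rigid space with the Frobenius modules over $\mathcal O^{+a}/p$ whose cohomology on every affinoid is almost finitely generated. In particular, the almost coherence theorem for $p$-adic nearby cycles has a converse.

**Contents.** 1. Introduction · 2. Holonomic $\varphi$-modules · 3. Sheaves on curves · 4. Sheaves on families of curves · References

## 1 Introduction

Fix a prime $p$, a complete algebraically closed extension $C$ of $\mathbb Q_p$, and a quasi-compact rigid space $X$ over $C$. The descent theorems of Mann [Man22] and Anschütz–Mann [AM24] attach to $X$ categories of quasi-coherent almost modules over $\mathcal O^+/p$ and $\mathcal O^+$. These categories carry the six operations for $p$-adic étale cohomology [Man22, ALM24]. Étale sheaves enter through the functor
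$$\mathrm{RH}(\mathcal F)=\mathcal F\otimes_{\mathbb F_p}\mathcal O^{+a}_X/p,$$
whose values are $\varphi$-modules. We determine which $\varphi$-modules come from constructible sheaves.

**Theorem 1.1** (Theorem 4.5). *The functor $\mathrm{RH}$ restricts to an equivalence*
$$D^b_{\mathrm{zc}}(X,\mathbb F_p)\xrightarrow{\ \sim\ }D_{\mathrm{hol}}(\mathcal O_X^{+a}/p)^\varphi$$
*between Zariski-constructible complexes and holonomic $\varphi$-modules.*

A bounded discrete $\varphi$-module $M$ is called *holonomic* if $H^i(Y,M)$ is almost finitely generated over $\mathcal O^+(Y)$ for all $i$ and all affinoids $Y\to X$. Here $Y$ may be defined over any complete algebraically closed extension of $C$ (Definition 2.1). For sheaves the theorem reads as follows.

**Theorem 1.2** (Theorem 4.5). *For a bounded complex $\mathcal F$ of étale $\mathbb F_p$-sheaves on $X$ with overconvergent cohomology, the following are equivalent.*

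*(i) $\mathcal F$ is Zariski-constructible.*

*(ii) For all $i$ and all $Y\to X$ as above, $H^i(Y,\mathcal F\otimes\mathcal O^+/p)$ is almost finitely generated over $\mathcal O^+(Y)$.*

Thus finiteness of cohomology alone forces the singularities of a sheaf to be cut out by analytic equations. This is special to the prime $p$. For $\ell\ne p$, the constant $\mathbb F_\ell$-sheaf on the closure of a disc in $\mathbb P^1$ has finite cohomology on every affinoid.

We build on two known results.

**Theorem 1.3** ([Man22, Theorem 3.9.23], [Zav21, §7]).

*(i) $\mathrm{RH}$ is fully faithful on overconvergent complexes, and it identifies lisse complexes with dualizable $\varphi$-modules.*

*(ii) Zariski-constructible complexes satisfy condition (ii) of Theorem 1.2.*

Bhatt and Lurie have constructed a closely related functor, also with almost coherent values on constructible sheaves (see [Bha21]). Pentland [Pen26] obtains an equivalence with prismatic crystals for $p$-Kummer sheaves that are constructible along a fixed normal crossings divisor on a smooth formal scheme. Theorem 1.1 involves no given stratification or model, and its content is that a stratification exists. The analogue in characteristic $p$ is due to Emerton–Kisin [EK04] and Bhatt–Lurie [BL19]. Our definition imitates Caro's overcoherent arithmetic $\mathcal D$-modules, and Theorem 1.1 plays the role of his dévissage theorem [Car07].

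We outline the proof. The difficulty is that holonomicity is a condition modulo $p$. It only sees special fibres of formal models, whereas we must produce equations in characteristic $0$.

In Section 2 we show that a holonomic $\varphi$-module comes from an étale complex with finite stalks. Using descent, we prove that such a complex on a polydisc is lisse over a dense open subset of the special fibre. This lets us replace the polydisc by a $\mathbb P^1$-bundle.

Section 3 treats $\mathbb P^1$. The main point is to exclude a local system on the complement of an infinite compact set, extended by zero. We use the following inequality.

**Proposition 1.4** (Proposition 3.4). *Let $\mathcal G$ be a holonomic complex on $\mathbb P^1$ and put $r(x)=\dim H^0(\mathcal G_{\bar x})$. Let $f$ be a non-constant rational function and $A$ its set of zeros and poles. If $z_1,\dots,z_m\notin A$ are distinct simple critical points of $f$ at which $\mathcal G$ is lisse, then*
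$$\sum_j r(z_j)\le \dim H^1(\mathbb P^1,\mathcal G)+\sum_{a\in A}r(a).$$

The proof twists $\mathcal G$ by a generic character of the Kummer tower of $f$. As in Witten's proof of the Morse inequalities [Wit82], each critical point then contributes a direct summand to the cohomology.

In Section 4 we argue by induction on the dimension. In the spirit of the semicontinuity theorem of Deligne and Laumon [Lau81], constructibility of direct images forces the singular points of the fibres to move continuously. Continuous functions on geometric points are analytic in $p$-adic geometry. This replaces the theorems of Hartogs and Radó and provides the equations.

### 1.1 Notations and conventions

Rigid spaces are quasi-separated adic spaces locally of finite type. We take them to be reduced, since nilpotents affect neither the étale site nor $\mathcal O^+/p$. The letter $C'$ denotes a complete algebraically closed extension of $C$.

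We fix $t\in C^\flat$ with $t^\sharp=p$, together with compatible rational powers, so that $\mathcal O^+/p=\mathcal O^{\flat+}/t$. Almost mathematics refers to the maximal ideal $\mathfrak m\subset\mathcal O_{C^\flat}$. Cohomology is étale, and tensor products and quotients of complexes are derived.

Overconvergent sheaves are the sheaves on Berkovich's étale site [Hub96, §8.3]. Accordingly, points and topological terms refer to Berkovich spaces. The one exception is *quasi-compact open*, which means a finite union of affinoid opens. An *étale neighbourhood* is one in Berkovich's sense, or an affinoid neighbourhood of the given point inside one. A geometric point $\bar x$ is given by a completed algebraic closure $C(\bar x)$ of the completed residue field $K(x)$.

We use the following standard facts [Hub96, Chapter 2, §8.2].

- A quasi-compact rigid space of dimension $d$ has $p$-cohomological dimension at most $2d$.
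- Pushforward along a quasi-compact map preserves overconvergence and commutes with filtered colimits. Its stalks are the cohomology of the geometric fibres.

A complex is *lisse at $x$* if its cohomology sheaves are locally constant with finite stalks near $x$. Lifting a basis of the stalk shows that it is then a constant complex on an étale neighbourhood. It is *Zariski-constructible* if it is lisse on the strata of a locally finite stratification by Zariski locally closed subsets. This condition is étale local [BH22].

For an affinoid $C$-algebra $B$, the ring $B^\circ$ is finite over every admissible model of $B$ [BGR84, §6.4]. Submodules of almost finitely generated $B^\circ$-modules are almost finitely generated, and all these modules are almost coherent [Zav21, §2].

## 2 Holonomic $\varphi$-modules

In this section we pass from $\varphi$-modules to sheaves, and from polydiscs to $\mathbb P^1$-bundles.

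### 2.1 $\varphi$-modules and their solutions

By [Man22, Proposition 3.3.16], the bounded discrete objects of $\mathcal D^a_\square(\mathcal O_X^+/p)$ are the bounded étale complexes of almost $\mathcal O^+/p$-modules with overconvergent cohomology. We call them *modules on $X$*. On modules, pushforward along a quasi-compact map is the étale pushforward, and it commutes with arbitrary base change [Man22, §3.3].

**Definition 2.1.**

(a) A *$\varphi$-module* is a module $M$ with an isomorphism $\varphi^*M\cong M$, where $\varphi$ is the Frobenius.

(b) A $\varphi$-module $M$ is *holonomic* if the following holds for every $C'$ and every affinoid $Y$ over $C'$ with a $C$-morphism $Y\to X$: the groups $H^i(Y,M)$ are almost finitely generated over $\mathcal O^+(Y)$. These objects form the category $D_{\mathrm{hol}}(\mathcal O_X^{+a}/p)^\varphi$.

(c) A *holonomic complex* is a bounded complex $\mathcal F$ of $\mathbb F_p$-sheaves with overconvergent cohomology such that $\mathrm{RH}(\mathcal F)$ is holonomic.

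Frobenius identifies $\mathcal O^+/p$ with $\mathcal O^{\flat+}/t^{p^n}$ for all $n$. Hence a $\varphi$-module structure on $M$ amounts to a derived $t$-complete almost $\mathcal O^{\flat+}$-complex lifting $M$, with a semilinear automorphism $\varphi$. Let $\widetilde M$ be the complex of almost elements of this lift, so that $\widetilde M=R\mathcal Hom(\mathfrak m,\widetilde M)$. We put
$$\mathrm{Sol}(M)=\widetilde M^{\varphi=1}.$$
This is right adjoint to $\mathrm{RH}$ and commutes with pushforward.

**Lemma 2.2.** *Let $N$ be a derived $t$-complete complex of $\mathcal O_{C^\flat}$-modules, and let $0<c<1$. If $t^c$ kills $H^*(N/t)$, then it kills $H^*(N)$. If in addition $N$ has a Frobenius-semilinear automorphism, then $N$ is almost zero.*

*Proof.* Let $H=H^i(N)$. The module $H/tH$ embeds into $H^i(N/t)$, so $t^cH=t^{1-c}\cdot t^cH$. Being an image of a map of derived complete modules, $t^cH$ is derived complete. Hence it vanishes. Applying $\varphi^{-n}$ replaces $c$ by $c/p^n$. ∎

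**Proposition 2.3.** *Let $M$ be a $\varphi$-module on $X$.*

*(i) $\mathrm{Sol}(M)$ is bounded and overconvergent, and its formation commutes with stalks. Moreover $\mathrm{Sol}(\mathrm{RH}(\mathcal F))=\mathcal F$ for every bounded overconvergent $\mathcal F$.*

*(ii) If $M$ is holonomic, then $\mathrm{Sol}(M)$ has finite-dimensional stalks and $\mathrm{RH}(\mathrm{Sol}(M))\cong M$.*

*Proof.* Write $t^c\widetilde M=t^c\mathcal O_{C^\flat}\otimes\widetilde M$. For $0<c<c'$, the map $\varphi$ is nilpotent on $t^c\widetilde M/t^{c'}\widetilde M$. By completeness, $\varphi-1$ is invertible on each $t^c\widetilde M$, hence on $\mathfrak m\otimes\widetilde M$.

Similarly $\varphi^{-1}$ is nilpotent on $t^{-c'}\widetilde M/t^{-c}\widetilde M$. So all the $t^{-c}\widetilde M$ have the same fixed points under $\varphi^{-1}$. These agree with the fixed points of their limit $\widetilde M$ and of their colimit $\widetilde M[1/t]$. Therefore
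$$\mathrm{Sol}(M)=\big(\widetilde M\otimes C^\flat/\mathfrak m\big)^{\varphi=1}.\tag{2.3.1}$$
The complex in brackets is a filtered colimit of iterated extensions of $\mathfrak m\otimes M$. This gives (i), the last assertion being the Artin–Schreier sequence on stalks.

By (i), we can check (ii) at a geometric point. There $M$ has almost finitely generated cohomology. By [Sch13, Lemma 2.12], applied as in the proof of [Sch13, Theorem 5.1], each system $H^i(\widetilde M/t^n)$ is almost isomorphic to $(\mathcal O_{C(\bar x)^\flat}/t^n)^{r}$ for some $r$, with the standard transition maps and Frobenius. This is (ii). ∎

### 2.2 Localization

Passing to a Laurent domain only slightly smaller than a given space changes cohomology in a controlled way.

**Lemma 2.4.** *Let $U$ be quasi-compact of dimension at most $d$, let $M$ be a module on $U$, and let $g\in\mathcal O^+(U)$.*

*(i) $R\Gamma(\{|g|=1\},M)=R\Gamma(U,M)[1/g]$.*

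*(ii) Let $0\neq\varpi\in\mathcal O_C$, and let $V$ be $\{|g|\le|\varpi|\}$ or $\{|g|\ge|\varpi|\}$. If $\varpi$ almost kills $H^*(U,M)$, then $\varpi^{2d+3}$ almost kills $H^*(V,M)$.*

*Proof.* Write $V=\{|v|\le |u|\}$, where $\{u,v\}=\{\varpi,g\}$, and let $j\colon V\to U$ be the inclusion. Sending $y$ to $v/u$ defines a map of overconvergent complexes
$$\mathrm{cone}\big(M[y]\xrightarrow{uy-v}M[y]\big)\longrightarrow Rj_*j^*M .$$
We compute its fibre at a geometric point $\bar x$.

If $x\in V$, then $uy-v=u\,(y-v/u)$ and the target has stalk $M_{\bar x}$. The fibre is the cone of $u(\bar x)$ on $M_{\bar x}[y]$.

If $x\notin V$, then $uy-v=-v\,(1-uy/v)$, and the second factor is a unit modulo $p$. The target has stalk $0$, so the fibre is the cone of $v(\bar x)$.

In both cases we take the cone of whichever of $u(\bar x),v(\bar x)$ has the larger absolute value, and this element divides $\varpi$. So $\varpi$ kills the cohomology sheaves of the fibre, and $\varpi^{2d+1}$ kills its cohomology groups. Taking $\varpi=1$ gives (i). In (ii), $\varpi^2$ kills the cohomology of the source, and the claim follows. ∎

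### 2.3 Stability properties

**Lemma 2.5.**

*(i) Holonomic complexes are stable under cones, pullbacks and extensions $C'/C$. They include the Zariski-constructible complexes.*

*(ii) Holonomicity can be checked on a finite cover by quasi-compact opens.*

*(iii) If $f\colon X'\to X$ is proper and $\mathcal F$ is holonomic on $X'$, then $Rf_*\mathcal F$ is holonomic and $\mathrm{RH}(Rf_*\mathcal F)\cong Rf_*\mathrm{RH}(\mathcal F)$.*

*Proof.* Part (i) follows from the definition and Theorem 1.3.(ii).

For the rest, let $W\to\operatorname{Spa}(B,B^\circ)$ be proper, and let $\mathcal F$ be holonomic on each member of a finite affinoid cover of $W$. Choose an admissible formal model $\mathfrak W\to\operatorname{Spf}B^\circ$ on which the cover is defined. It is proper by [Tem00]. By Lemma 2.4.(i), the direct image of $\mathrm{RH}(\mathcal F)$ on $\mathfrak W/p$ has quasi-coherent cohomology sheaves. They are almost coherent by hypothesis. Proper pushforward preserves almost coherence [Zav21, §5], so $H^*(W,\mathrm{RH}(\mathcal F))$ is almost finitely generated over $B^\circ$.

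Taking $W$ to be the affinoid itself gives (ii). Together with base change, the general case shows that $Rf_*\mathrm{RH}(\mathcal F)$ is a holonomic $\varphi$-module. Its solution complex is $Rf_*\mathcal F$, so Proposition 2.3 gives (iii). ∎

In particular, if $\mathcal F$ is holonomic and $j$ is a Zariski open immersion, then $j_!j^*\mathcal F$ is holonomic.

### 2.4 Reduction to $\mathbb P^1$-bundles

**Proposition 2.6.** *Let $\mathcal F$ be holonomic on the closed unit polydisc $\mathbb B^d$, with $d\ge1$. After a linear change of coordinates, write $\mathbb B^d=S\times\{|T|\le1\}$ with $S=\mathbb B^{d-1}$. There are a non-constant monic $h\in\mathcal O^+(S)[T]$, a nowhere dense Zariski closed $R\subset\mathbb P^1_S$, and a holonomic complex $\mathcal G$ on $\mathbb P^1_S$ such that:*

*(i) the restrictions of $\mathcal F$ and $\mathcal G$ to $\{|h|=1\}$ are lisse;*

*(ii) $\mathcal G$ is lisse on $\{|T|>1\}\setminus R$;*

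*(iii) on $\mathbb B^d\setminus R$, the complex $\mathcal G$ is étale locally isomorphic to $\mathcal F^{\oplus n}$ for some $n\geq 1$.*

*Proof.* Let $\xi$ be the Gauss point, so that $K(\xi)$ is a completion of $E=C(T_1,\dots,T_d)$. By Krasner's lemma, every finite extension of $K(\xi)$ has the form $E'\otimes_EK(\xi)$ with $E'/E$ finite.

Given such an $E'$, let $h$ run through the polynomials of Gauss norm $1$ which are divisible by $T_1\cdots T_d$ and vanish on the branch locus of $E'/E$. Normalization in $E'$ gives a finite étale cover $U_h$ of $\{|h|=1\}\subset\mathbb B^d$. The limit of the $U_h$ is the unique point above $\xi$.

The stalk $\mathcal F_{\bar\xi}$ is finite-dimensional. So we can choose $E'$, $h$ and a map $L\to\mathcal F|_{U_h}$ from a constant complex which is an isomorphism at $\bar\xi$. Its cone $\mathcal K$ is holonomic, and
$$\varinjlim_h H^*(U_h,\mathrm{RH}(\mathcal K))=0.$$
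These groups are almost finitely generated, and the transition maps are localizations by Lemma 2.4.(i). After replacing $h$ by a multiple, $p^{1/2}$ therefore kills $H^*(U_h,\mathrm{RH}(\mathcal K))$. Lemma 2.2 now gives $R\Gamma(U_h,\mathrm{RH}(\mathcal K))=0$.

Adjoining the $p^n$-th roots of the $T_i$ gives a Galois cover of $U_h$ with a $p$-group as Galois group. The direct image of $\mathbb F_p$ along it is an iterated extension of constant sheaves. Hence $\mathrm{RH}(\mathcal K)$ has no cohomology on these covers, nor on their affinoid perfectoid limit $U_\infty$.

The space $U_\infty$ has finite $\mathrm{dim.trg}$ over $C$. By the descent theorem ([AM24, Theorems 1.1 and 1.2], due modulo $p$ to [Man22]), global sections define an equivalence
$$\mathcal D^a_\square(\mathcal O^+_{U_\infty}/p)\cong\mathcal D^a_\square(\mathcal O^+(U_\infty)/p).$$
Thus $\mathcal K=0$, that is, $\mathcal F|_{U_h}\cong L$.

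The set $\{|h|=1\}$ depends only on the reduction of $h$. After a linear change of coordinates we may therefore take $h$ monic in $T$. Then $\mathbb P^1_S$ is covered by the quasi-compact opens $\{|h|\le1\}=\mathbb B^d$ and $\{|h|\ge1\}$.

Let $g\colon Y\to\mathbb P^1_S$ be the finite map obtained by normalization in $E'$, and let $R$ be its branch locus. Glue $g^*\mathcal F$ over the first open to $L$ over the second, along $U_h$. Let $\mathcal G$ be the direct image under $g$. It is holonomic by Lemma 2.5, and (i)–(iii) hold by construction. ∎

## 3 Sheaves on curves

In this section we prove Theorem 1.2 for $X=\mathbb P^1$.

### 3.1 Kummer twists

Fix $\varepsilon=(1,\zeta_p,\dots)\in C^\flat$ and the corresponding generator $\gamma$ of $\Gamma=\mathbb Z_p(1)$. Put $\Lambda=\mathbb F_p[[\Gamma]]=\mathbb F_p[[b]]$, with $b=\gamma-1$. The Kummer torsor defines a rank one $\Lambda$-local system on $\mathbb G_m$. Let $\mathcal E$ be its extension by zero to $\mathbb P^1$.

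For $\chi\in1+\mathfrak m$, let $\mathcal L_\chi=\mathcal E\otimes_\Lambda\mathcal O^{\flat+}$ via $\gamma\mapsto\chi$, viewed as a system of étale sheaves modulo powers of $t$. Its isomorphism class is invariant under $T\mapsto cT$ for $c\in C^\times$.

Let $f\colon\mathbb P^1\to\mathbb P^1$ be non-constant, $U\subset\mathbb P^1$ a quasi-compact open, and $\mathcal G$ a bounded overconvergent complex. We put
$$N_\chi(U,\mathcal G,f)=R\varprojlim_nR\Gamma(U,\mathcal G\otimes f^*\mathcal L_\chi/t^n),\qquad\Phi(U,\mathcal G,f)=N_\chi(U,\mathcal G,f)[1/t].$$
Both satisfy Mayer–Vietoris for finite covers. From now on we fix $\chi\neq1$ with $|\chi-1|\ne|\varepsilon-1|^{p^n}$ for all $n\in\mathbb Z$.

Call $(U,\mathcal G)$ *negligible* if a power of $t$ kills the cohomology of $N_\chi(U,\mathcal G,\mathrm{id})$. Frobenius identifies $N_{\chi^{1/p}}$ with $N_\chi$. By Lemma 2.2, negligibility is therefore equivalent to each of the following conditions:

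- for every $c>0$ there is an $m$ such that $t^c$ kills $H^*(N_{\chi^{1/p^m}}/t)$;
- there is such an $m$ for some $c<1$.

**Lemma 3.1.** *Let $U\subset\mathbb P^1$ be a quasi-compact open.*

*(i) $(U,\mathbb F_p)$ is negligible.*

*(ii) If $q\colon\mathbb P^1\to\mathbb P^1$ has degree $2$ and $U$ contains no branch point of $q$, then $\Phi(q^{-1}U,\mathbb F_p,q)=0$.*

*Proof.* (i) First let $U=\{|T|\le1\}$. Its cover by the perfectoid disc is a $\Gamma$-torsor away from $0$, and $\mathcal L_\chi$ vanishes at $0$. As in [Sch13, Lemma 5.5], $N_\chi$ is therefore almost isomorphic to the $\Gamma$-cohomology of
$$\widehat{\bigoplus}_{\alpha\in\mathbb Z[1/p],\,\alpha>0}\mathcal O_{C^\flat}\,(T^\flat)^\alpha ,$$
where $\gamma$ acts on the summand $\alpha$ by $\chi^{\pm1}\varepsilon^\alpha$. By the choice of $\chi$ we have $|\chi^{\pm1}\varepsilon^\alpha-1|\ge|\chi-1|$. So this disc is negligible, and so is $\{|T|\ge1\}$.

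Now let $U$ be negligible and $g\in\mathcal O^+(U)$. Suppose $|p|^{1/6}\le|\varpi|\le1$. Lemma 2.4 with $d=1$ takes the first condition above for $U$ to the second condition for $\{|g|\le|\varpi|\}$ and $\{|g|\ge|\varpi|\}$. So these are negligible. By iteration and Mayer–Vietoris, the same holds for every $\varpi\ne0$.

Hence all Laurent domains in the two discs are negligible. Every quasi-compact open of $\mathbb P^1$ is a finite union of such domains, and we conclude by Mayer–Vietoris.

(ii) It suffices to show that $(U,q_*\mathbb F_p)$ is negligible. For $p=2$, the sheaf $q_*\mathbb F_p$ on $U$ is an extension of $\mathbb F_p$ by itself, so (i) applies.

For odd $p$ we have $q_*\mathbb F_p=\mathbb F_p\oplus\mathcal K$, where $\mathcal K$ is the quadratic character attached to a unit $u$ on $U$. By Mayer–Vietoris and rescaling $u$, we may assume $|p|^{1/5}\le|u|\le1$ on $U$. Then $\sqrt u$ defines a map $\mathcal O^+/p\to\mathcal K\otimes\mathcal O^+/p$ whose kernel and cokernel are killed by $p^{1/10}$. So the first condition for $\mathbb F_p$ implies the second for $\mathcal K$. ∎

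**Lemma 3.2.** *Let $\mathcal G$ be holonomic on $\mathbb P^1$, and let $j$ be the inclusion of the complement of $f^{-1}\{0,\infty\}$. Then $\Phi(\mathbb P^1,\mathcal G,f)$ is represented by a complex of $C^\flat$-vector spaces whose $i$-th term has the finite dimension $\dim H^i(\mathbb P^1,j_!j^*\mathcal G)$.*

*Proof.* The complex $K=R\varprojlim R\Gamma(\mathbb P^1,\mathcal G\otimes f^*\mathcal E/b^n)$ is derived $b$-complete. By Lemma 2.5, $K/b=R\Gamma(\mathbb P^1,j_!j^*\mathcal G)$ is finite-dimensional. So $K$ is perfect over $\Lambda$, and its minimal free model has the stated ranks.

The natural map $K\otimes_\Lambda\mathcal O_{C^\flat}\to N_\chi(\mathbb P^1,\mathcal G,f)$ is an almost isomorphism modulo $\chi-1$, by Lemma 2.5.(iii) for $j_!j^*\mathcal G$. Both sides are derived complete, so it is an almost isomorphism. ∎

### 3.2 A Morse inequality

For a disc $D=\{|T-z|\le\rho\}$ with $\rho\in|C^\times|$, write $\partial D=\{|T-z|=\rho\}$.

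**Lemma 3.3.** *Let $z$ be a simple critical point of $f$ with $f(z)\ne0,\infty$. For all sufficiently small discs $D$ around $z$,*
$$\Phi(\partial D,\mathbb F_p,f)=0\qquad\text{and}\qquad H^1\Phi(D,\mathbb F_p,f)\ne0 .$$

*Proof.* In a suitable local coordinate $\zeta$ we have $f=f(z)(1+\zeta^2)$. As $\mathcal L_\chi$ is invariant under scaling, it suffices to treat a single example. We take $q(w)=(w+w^{-1})/2$ and $z=1$.

Let $D_\pm$ be small discs of the same radius around the critical points $\pm1$. They are the preimages of small discs around the two branch points, and likewise for their boundaries. By Lemma 3.1.(ii), $\Phi$ vanishes on $\partial D_\pm$ and on the complement of the two open discs. Hence
$$\Phi(\mathbb P^1,\mathbb F_p,q)=\Phi(D_+,\mathbb F_p,q)\oplus\Phi(D_-,\mathbb F_p,q),$$
and $w\mapsto-w$ exchanges the summands. The set $q^{-1}\{0,\infty\}$ has four points. By Lemma 3.2, the left side lies in degrees $0,1,2$ and has Euler characteristic $-2$. So its $H^1$ is non-zero. ∎

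**Proposition 3.4.** *Let $\mathcal G$ be holonomic on $\mathbb P^1$, and put $r(x)=\dim H^0(\mathcal G_{\bar x})$ and $A=f^{-1}\{0,\infty\}$. Let $z_1,\dots,z_m\notin A$ be distinct simple critical points of $f$ at which $\mathcal G$ is lisse. Then*
$$\sum_j r(z_j)\le \dim H^1(\mathbb P^1,\mathcal G)+\sum_{a\in A}r(a).$$

*Proof.* Choose disjoint discs $D_j$ around the $z_j$ as in Lemma 3.3, so small that $\mathcal G$ is constant on each. Let $V$ be the complement of the corresponding open discs, so that $V\cap D_j=\partial D_j$. Since $\Phi(\partial D_j,\mathcal G,f)=0$, Mayer–Vietoris gives
$$\Phi(\mathbb P^1,\mathcal G,f)=\Phi(V,\mathcal G,f)\oplus\bigoplus_j\mathcal G_{z_j}\otimes\Phi(D_j,\mathbb F_p,f).$$
By Lemmas 3.3 and 3.2 we get $\sum_j r(z_j)\le\dim H^1(\mathbb P^1,j_!j^*\mathcal G)$. Now use the triangle $j_!j^*\mathcal G\to\mathcal G\to\bigoplus_{a\in A}\mathcal G_a$. ∎

### 3.3 Constructibility on the projective line

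**Theorem 3.5.** *Every holonomic complex $\mathcal G$ on $\mathbb P^1$ is Zariski-constructible.*

*Proof.* We may assume $\mathcal G\in D^{\ge0}$. It suffices to show that $\mathcal H=\mathcal H^0(\mathcal G)$ is Zariski-constructible. Indeed, $\tau^{\ge1}\mathcal G$ is then holonomic, and we can induct on the amplitude. For $U$ affinoid and étale over $\mathbb P^1$, the module $H^0(U,\mathcal H\otimes\mathcal O^+/p)$ equals $H^0(U,\mathcal G\otimes\mathcal O^+/p)$. So all its submodules are almost finitely generated.

*Step 1: supports of sections.* Let $U=\operatorname{Spa}(B,B^\circ)$ be connected, and let $\sigma\in\mathcal H(U)$ have support $Z\ne U$. We claim that $Z$ is a finite set of classical points.

As $Z$ is closed, there is a classical point outside it. Choose a meromorphic function $u$ on $U$ whose only pole is that point. Let $\|\cdot\|$ be the supremum seminorm over $Z$ on $B[u]$.

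If $\|v\|<1$, then $\sigma\otimes v$ is a section of $\mathcal H\otimes\mathcal O^+/p$ near $Z$, and it extends by zero to $U$. It vanishes only if $\|v\|\le|p|$. These sections form an almost finitely generated $B^\circ$-module. So there are $v_1,\dots,v_n$ such that every $v$ with $\|v\|<1$ satisfies
$$\Big\|p^{1/2}v-\sum b_iv_i\Big\|\le|p|\qquad\text{for some }b_i\in B^\circ.$$
By successive approximation, the $v_i$ generate the separated completion of $B[u]$ as a $B$-module. Hence some monic $F\in B[X]$ satisfies $F(u)=0$ on $Z$. The function $F(u)$ has a pole, so it is non-zero. This proves the claim.

*Step 2: punctual sections.* For a classical point $x$, let $\mathcal P_x\subset\mathcal H$ be the subsheaf of sections supported at $x$. Suppose infinitely many $\mathcal P_x$ were non-zero. Then, for one of the two standard discs $U$, the module $H^0(U,\mathcal H\otimes\mathcal O^+/p)$ would contain an infinite direct sum of modules $\mathcal O_C/p$. Such a sum is not almost finitely generated.

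So $\mathcal P=\bigoplus\mathcal P_x$ is Zariski-constructible, and $\mathcal H/\mathcal P$ has no punctual sections. Replacing $\mathcal G$ by the cone of $\mathcal P\to\mathcal G$, we may assume $\mathcal P=0$. By Step 1, every section of $\mathcal H$ on a connected $U$ is now zero or nowhere zero. In particular each stalk $\mathcal H_{\bar x}$ extends to a constant subsheaf on an étale neighbourhood of $\bar x$.

*Step 3: the rank at classical points.* This step applies to any holonomic $\mathcal G$. Let $\Omega$ be the set of classical points at which $\mathcal G$ is lisse. It is open in $\mathbb P^1(C)$, and it meets every disc by Proposition 2.6.(i). Put $h^1=\dim H^1(\mathbb P^1,\mathcal G)$.

We first show that $r$ is constant on $\Omega$. Take two points of $\Omega$, which we may assume to be $0$ and $\infty$. Let $Q$ be a polynomial of degree $n$ with $n-1$ distinct critical points close to $0$. For small $\lambda\ne0$, all zeros of $f=1+\lambda Q$ are close to $\infty$. Proposition 3.4 gives
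$$(n-1)\,r(0)\le h^1+(n+1)\,r(\infty).$$
Letting $n$ grow, we get $r(0)\le r(\infty)$. By symmetry $r$ has a constant value $r_0$ on $\Omega$.

Next let $a_1,\dots,a_n\in C$ be distinct, with $r(a_i)<r_0$. Put $Q=\prod(T-a_i)$ and $f=(T-c)Q$. The finite critical points of $f$ are the solutions of $T+Q/Q'=c$. For $c$ in a suitable small disc there are $n$ of them. They are simple, they are not zeros of $f$, and each depends on $c$ through a local isomorphism. Since $\Omega$ is open and dense, we can choose $c$ so that all of them lie in $\Omega$, and so that $c\in\Omega$. Proposition 3.4 gives
$$nr_0\le h^1+n(r_0-1)+r_0+r(\infty).$$
This bounds $n$. Thus $r<r_0$ at only finitely many classical points.

*Step 4: conclusion.* Let $x$ be a non-classical point, and let $\tau\in C(\bar x)$ be the value of $T$. Every $\tau'$ with $|\tau'-\tau|<\inf_{a\in C}|\tau-a|$ is a classical point of $\mathbb P^1_{C(\bar x)}$ above $x$. There are infinitely many of these, so Step 3 over $C(\bar x)$ gives $r(x)\ge r_0$.

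By Step 2 and the density of $\Omega$, we have $r\le r_0$ everywhere. So $r=r_0$ outside a finite set of classical points. There the constant subsheaves of Step 2 are all of $\mathcal H$, and $\mathcal H$ is lisse. ∎

## 4 Sheaves on families of curves

In Sections 4.1 and 4.2 we fix $d\ge2$ and assume that holonomic complexes on spaces of dimension less than $d$ are Zariski-constructible. We fix $S$, $h$, $R$ and $\mathcal G$ as in Proposition 2.6, and we write $\pi$ for the projection of a $\mathbb P^1$-bundle.

### 4.1 The singular locus

Zariski-constructible complexes on $\mathbb P^1$ are algebraic, with the same cohomology [BH22, §3]. By Theorem 3.5 this applies to all geometric fibres of a holonomic complex on a $\mathbb P^1$-bundle.

Let $\mathcal A$ be such a complex on $\mathbb P^1_{C'}$, and let $a$ be a classical point. Consider the maps from the stalks $\mathcal H^i(\mathcal A)_a$ to the geometric generic stalks. Let $\mu_a(\mathcal A)$ be the sum over $i$ of the dimensions of their kernels and cokernels. It vanishes exactly when $\mathcal A$ is lisse at $a$.

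For distinct $c_1,c_2\in C$, put $\mathcal J=j_{1!}\mathbb F_p\otimes Rj_{2*}\mathbb F_p$, where $j_k$ is the inclusion of $\mathbb P^1\setminus\{c_k\}$.

**Lemma 4.1.** *Suppose that $\mathcal A$ is lisse at $c_1$ and $c_2$.*

*(i) $\sum_i\dim H^i(\mathbb P^1,\mathcal A\otimes\mathcal J)=\sum_a\mu_a(\mathcal A)$.*

*(ii) The image of $H^i(\mathbb P^1,\mathcal A\otimes\mathcal J)$ in $H^0(\mathbb P^1\setminus\{c_1,c_2\},\mathcal H^i(\mathcal A))$ is the space of sections with finite support.*

*Proof.* The cohomology in question is that of $j_{1!}j_1^*\mathcal A$ on the affine line $\mathbb P^1\setminus\{c_2\}$. On this line, the sheaf $j_{1!}j_1^*\mathcal H^i(\mathcal A)$ has no $H^2$, so the hypercohomology spectral sequence degenerates.

Its $H^0$ consists of the sections with finite support, that is, it is the sum of the kernels above. This proves (ii). In characteristic $0$, its Euler characteristic is the sum over $a$ of the dimension of the kernel minus that of the cokernel. So the dimension of its $H^1$ is the sum of the dimensions of the cokernels, which proves (i). ∎

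Let $\mathcal G'$ be holonomic on $\mathbb P^1_{S'}$, with $S'$ affinoid of dimension $d-1$. We put
$$\mathcal N(\mathcal G')=R\pi_*(\mathcal G'\otimes\mathcal J).$$
The complex $\mathcal J$ is built from $\mathbb F_p$ and two skyscraper sheaves. So $\mathcal N(\mathcal G')$ is holonomic by Lemma 2.5, and hence Zariski-constructible by our assumption.

Choose $c_1,c_2$ with $|c_k|>1$ and $S\times\{c_k\}\not\subset R$. Let $S^\circ\subset S$ be a dense Zariski open subset over which $\mathcal N(\mathcal G)$ is lisse and both sections avoid $R$. Bounded analytic functions on $S^\circ$ extend to $S$ [Bar76]. In particular $S^\circ$ is connected.

Let $r_i$ be the rank of $\mathcal H^i(\mathcal G)$ along $S^\circ\times\{c_1\}$. It is the generic rank on every geometric fibre over $S^\circ$. Finally, let $\Sigma\subset\mathbb P^1_{S^\circ}$ be the closed set of points at which $\mathcal G$ is not lisse.

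**Proposition 4.2.** *For every geometric point $\bar s$ of $S^\circ$, the fibre $\Sigma_{\bar s}$ is the set of points at which $\mathcal G_{\bar s}$ is not lisse. In particular it is a finite set of classical points, of cardinality bounded independently of $\bar s$.*

*Proof.* The second assertion follows from the first and Lemma 4.1.(i).

For the first, pass to an étale neighbourhood $(S',s)$ of $\bar s$ on which $\mathcal N(\mathcal G)$ is constant. Then finitely many classes in $H^*(\mathbb P^1_{S'},\mathcal G\otimes\mathcal J)$ restrict to a basis on every geometric fibre. They define sections of the sheaves $\mathcal H^i(\mathcal G)$ over $S'\times(\mathbb P^1\setminus\{c_1,c_2\})$. Let $P$ be the union of their supports, a closed subset. By Lemma 4.1.(ii), the geometric fibres of $P$ consist exactly of the points carrying a non-zero punctual section on that fibre.

Let $V\subset\mathbb P^1_s$ be the image of the lisse locus of $\mathcal G_{\bar s}$. It is connected and disjoint from $P$. The subset $V_0\subset V$ where $\mathcal G$ itself is lisse is open and contains $c_1$ and $c_2$. We must show that $V_0$ is closed in $V$.

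Let $x\in V\setminus\{c_1,c_2\}$ lie in the closure of $V_0$. Choose an étale neighbourhood $W$ of $\bar x$ avoiding $P$, together with maps $\alpha_i\colon\mathbb F_p^{r_i}\to\mathcal H^i(\mathcal G)|_W$ that are bijective at $\bar x$. By [Ber93, Theorem 3.7.2], after refining $W$ there is an étale $S''\to S'$ such that $W$ maps smoothly to $S''$ with geometrically connected fibres. Such a map is open [Ber93, §3.7].

On a geometric fibre of $W$, the sheaf $\mathcal H^i(\mathcal G)$ has no punctual sections. So its stalks have dimension at most $r_i$, and a section vanishing at one point vanishes on the whole fibre. Consequently, if $\alpha_i$ is bijective at one point of a fibre, then it is bijective on that fibre.

This applies to the fibre through $\bar x$, which contains a point $x'$ above $V_0$. As $\mathcal G$ is lisse at $x'$, the $\alpha_i$ are bijective near $x'$. Hence they are bijective on all nearby fibres, and so near $\bar x$. Thus $x\in V_0$. ∎

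### 4.2 Analyticity of the singular locus

By Propositions 2.6.(i) and 4.2, $\Sigma$ does not meet $\{|h|=1\}$. So
$$\Sigma^{\mathrm{in}}=\Sigma\cap\{|T|\le1\}=\Sigma\cap\{|h|<1\}$$
is open and closed in $\Sigma$, and the rest of $\Sigma$ lies in $R$. We first show that a singular point either persists in all nearby fibres or only over a thin set.

**Lemma 4.3.** *Let $a\in\Sigma^{\mathrm{in}}_{\bar s}$, and let $\rho\in|C^\times|$ be sufficiently small. There are a connected affinoid étale neighbourhood $S'$ of $\bar s$ and $c\in\mathcal O(S')$ with $|c(\bar s)-a|<\rho$, such that the tube $D=\{|T-c|\le\rho\}\subset\mathbb P^1_{S'}$ has the following property. The image of $\Sigma\cap D$ in $S'$ is either all of $S'$ or contained in a nowhere dense Zariski closed subset.*

*Proof.* The complex $\mathcal G_{\bar s}$ is algebraic. In characteristic $0$, the roots of $T-a$ generate an algebraic closure of the henselian local field at $a$. So there is an $e\ge1$ such that the pullback of $\mathcal G_{\bar s}$ along $z\mapsto a+z^e$ is a constant complex on a punctured disc around $0$. Take $\rho=|\varpi|$, with $\varpi\in C$, so small that this punctured disc contains the circle $|z|^e=\rho$.

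The elements of $C(\bar s)$ that extend to an étale neighbourhood are dense. Choose $S'$ and $c$ with $c(\bar s)$ so close to $a$ that $(T-c(\bar s))/(T-a)$ has an $e$-th root on the circle $|T-a|=\rho$. Let $\mathcal G'$ be the pullback of $\mathcal G$ along
$$S'\times\{|z|\le1\}\to D,\qquad z\mapsto c+\varpi z^e.$$
In the fibre over $\bar s$, it is isomorphic to a constant complex $L$ on the circle $|z|=1$.

As $\Sigma$ is closed, we can shrink $S'$ so that $\Sigma$ misses $\{|T-c|=\rho\}$. The direct image of $\mathcal G'$ along $S'\times\{|z|=1\}\to S'$ is overconvergent. After refining $S'$, the trivialization therefore extends to a map $L\to\mathcal G'$ on $S'\times\{|z|=1\}$. This is a map of lisse complexes on a connected space, so it is an isomorphism.

Glue $\mathcal G'$ to $L$ on $S'\times\{|z|\ge1\}$. By Lemma 2.5 we obtain a holonomic complex $\mathcal G''$ on $\mathbb P^1_{S'}$. By Lemma 4.1.(i) and Proposition 4.2, the stalk of $\mathcal N(\mathcal G'')$ at $\bar s'$ is non-zero exactly when $\Sigma_{\bar s'}$ meets $D$. So the image of $\Sigma\cap D$ is Zariski-constructible. It is also compact, and $S'$ is irreducible. The claim follows. ∎

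Recall from [BH22, §2.1] that a point $s$ is *weakly Shilov* if the residue field of $K(s)$ has transcendence degree $\dim_s S$ over that of $C$. Such points are dense and lie on no nowhere dense Zariski closed subset. The notion is invariant under étale maps.

**Proposition 4.4.** *There is a non-zero $F\in\mathcal O(S)[T]$ which vanishes on $\Sigma^{\mathrm{in}}_{\bar s}$ for every weakly Shilov point $s\in S^\circ$.*

*Proof.* Let $Z\subset\Sigma^{\mathrm{in}}$ be the closure of the set of points of $\Sigma^{\mathrm{in}}$ lying over weakly Shilov points.

Let $a\in Z_{\bar s}$, and take a tube $D$ over $S'$ as in Lemma 4.3, small enough to lie in $\{|h|<1\}$. We claim that $Z\cap D$ surjects onto $S'$. The tube is a neighbourhood of $a$, so the image of $\Sigma\cap D$ contains a weakly Shilov point. By the lemma this image is all of $S'$. Hence the image of the compact set $Z\cap D$ contains all weakly Shilov points of $S'$, which proves the claim.

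Let $n$ be the largest cardinality of a geometric fibre of $Z$. It is finite by Proposition 4.2, and we may assume $n\ge1$. For each geometric point $\bar s$ of $S^\circ$, define $F_{\bar s}\in\mathcal O_{C(\bar s)}[T]$ by
$$F_{\bar s}=\begin{cases}\prod_{i\ne j}(a_i-a_j)\prod_i(T-a_i)&\text{if }Z_{\bar s}=\{a_1,\dots,a_n\}\text{ has }n\text{ elements},\\ 0&\text{otherwise.}\end{cases}$$
We claim that the coefficients of $F_{\bar s}$ can be approximated by analytic functions, étale locally and to any precision.

Let $Z_{\bar s}=\{a_1,\dots,a_m\}$ and let $\rho$ be small. Choose disjoint tubes $D_j=\{|T-u_j|\le\rho\}$ around the $a_j$ as above, over a common $S'$. Since $Z$ is closed, we can shrink $S'$ so that $Z_{S'}\subset\bigcup D_j$. Every geometric fibre of $Z_{S'}$ meets every $D_j$. There are two cases.

- If $m=n$, every geometric fibre has exactly one point in each $D_j$. So on $S'$ the coefficients of $F_{\bar s'}$ are within $\rho$ of those of $\prod_{i\ne j}(u_i-u_j)\prod_i(T-u_i)$.
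- If $m<n$, a geometric fibre with $n$ points has two of them in the same tube. So on $S'$ all coefficients of $F_{\bar s'}$ have absolute value at most $\rho$.

This proves the claim. After multiplication by $p$, the local approximations of each coefficient glue to compatible sections of $\mathcal O^+/p^k$ on $S^\circ$ for all $k$. They therefore define a section of the completed structure sheaf $\widehat{\mathcal O}$.

As $S^\circ$ is smooth, $H^0(S^\circ_{\text{proét}},\widehat{\mathcal O})=\mathcal O(S^\circ)$ by [Sch13, Corollary 6.19]. So the $F_{\bar s}$ are the values of a single $F\in\mathcal O(S^\circ)[T]$. Its coefficients are bounded, hence extend to $S$. By construction $F$ is non-zero and vanishes on $Z$. ∎

### 4.3 Main theorem

We can now prove Theorems 1.1 and 1.2.

**Theorem 4.5.** *Every holonomic complex on a quasi-compact rigid space $X$ over $C$ is Zariski-constructible. The functors $\mathrm{RH}$ and $\mathrm{Sol}$ are inverse equivalences between $D^b_{\mathrm{zc}}(X,\mathbb F_p)$ and $D_{\mathrm{hol}}(\mathcal O_X^{+a}/p)^\varphi$.*

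*Proof.* The second assertion follows from the first, Theorem 1.3 and Proposition 2.3. We prove the first by induction on $d=\dim X$. For $d=0$ it is Proposition 2.3.(ii).

Let $d\ge1$. We claim that a holonomic complex on $\mathbb B^d$ is lisse on a dense Zariski open subset. By Proposition 2.6.(iii), it suffices to show this for the complex $\mathcal G$ on $\mathbb P^1_S$ constructed there. For $d=1$ this is Theorem 3.5.

For $d\ge2$, take $F$ from Proposition 4.4. Let $H=R\cup\{F=0\}\cup\{T=\infty\}$, and let $j$ be the inclusion of its complement. Form $\mathcal N(j_!j^*\mathcal G)$ using two constants of absolute value greater than $1$ whose sections do not lie in $H$. Choose a dense Zariski open $S^{\circ\circ}\subset S^\circ$ over which:

- $\mathcal N(j_!j^*\mathcal G)$ is lisse;
- the two sections avoid $H$;
- the geometric fibres of $H$ have a constant finite cardinality $m$.

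By Lemma 4.1.(i), the total rank of $\mathcal N(j_!j^*\mathcal G)$ at a geometric point $\bar s$ of $S^{\circ\circ}$ is
$$m\sum_ir_i+\sum_{a\notin H_{\bar s}}\mu_a(\mathcal G_{\bar s}).$$
This number does not depend on $\bar s$. By Proposition 4.4, the second sum vanishes at weakly Shilov points. Hence it vanishes everywhere. By Proposition 4.2, $\mathcal G$ is lisse on $\mathbb P^1_{S^{\circ\circ}}\setminus H$. This proves the claim.

Now let $\mathcal F$ be holonomic on $X$. Zariski-constructibility is local, so we may assume that $X$ is affinoid. Choose a Noether normalization $g\colon X\to\mathbb B^d$. By Lemma 2.5 and the claim, $g_*\mathcal F$ is lisse on a dense Zariski open $V$, and we may assume that $g$ is étale over $V$.

On $g^{-1}(V)$ the complex $\mathcal F$ is a direct summand of $g^*g_*\mathcal F$, hence lisse. The complement of $g^{-1}(V)$ has dimension less than $d$, so $\mathcal F$ is Zariski-constructible there by induction. ∎

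We record some consequences.

**Corollary 4.6.**

*(i) Holonomic $\varphi$-modules are stable under tensor products. Each is dualizable on a dense Zariski open subset.*

*(ii) A closed subset $Z$ of the Berkovich space of $X$ is Zariski closed if and only if the constant sheaf $\mathbb F_{p,Z}$ is holonomic.*

*(iii) The functor $\mathcal F\mapsto\mathcal F\widehat\otimes\,\mathbb A^a_{\inf}$ is an equivalence between the following two categories of complexes on $X_{\text{proét}}$:*

- *derived $p$-complete $\mathbb Z_p$-complexes $\mathcal F$ with $\mathcal F/p\in D^b_{\mathrm{zc}}(X,\mathbb F_p)$;*
- *derived $(p,[t])$-complete almost $\mathbb A_{\inf}$-complexes $M$ with a Frobenius-semilinear automorphism such that $M/(p,[t])$ is holonomic.*

*Proof.* Part (i) holds for Zariski-constructible complexes, and $\mathrm{RH}$ is symmetric monoidal. For (ii), a closed Zariski-constructible subset is Zariski closed.

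In (iii), the right adjoint takes Frobenius fixed points of almost elements. Both functors commute with reduction modulo $p$. There they become $\mathrm{RH}$ and $\mathrm{Sol}$, because (2.3.1) also holds on the pro-étale site. By Theorem 4.5 they preserve the two categories, and the unit and counit are isomorphisms modulo $p$. By completeness these are isomorphisms. ∎

Finally we show that almost coherence of the nearby cycles on one smooth model does not imply constructibility.

**Example 4.7.** Let $X=\operatorname{Spa}C\langle T_1^{\pm1},T_2^{\pm1}\rangle$, with its Kummer torsor under $\Gamma^2$, and let $\ell\ne p$ be a prime. Let $V$ be the Pontryagin dual of $\mathbb F_p[[b_1,b_2]]/(b_2-b_1^\ell)$. This smooth representation of $\Gamma^2$ defines an overconvergent sheaf $\mathcal F$ of infinite rank. Up to almost isomorphism,
$$R\Gamma(X,\mathrm{RH}(\mathcal F))=\bigoplus_{\zeta\in\mu_{p^\infty}^2}\mathcal O^+(X)\otimes_{\mathcal O_C}R\Gamma\big(\Gamma^2,V\otimes\mathcal O_C/p\,(\zeta)\big).$$

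Each complex $R\Gamma(\Gamma^2,V\otimes\mathcal O_C/p\,(\zeta))$ is perfect over $\mathcal O_C/p$, because it is so modulo the nilpotent ideal $(\zeta_1-1,\zeta_2-1)$. Up to replacing $\zeta$ by $\zeta^{-1}$, its cohomology is killed by $(\zeta_2-1)-(\zeta_1-1)^\ell$. For $\zeta\ne1$ the two terms have different valuations. So the valuation of their difference tends to $0$ as the order of $\zeta$ grows.

Hence $H^*(X,\mathrm{RH}(\mathcal F))$ is almost finitely generated over $\mathcal O^+(X)$, although $\mathcal F$ is not Zariski-constructible.

**Remark 4.8.** We do not know whether, in Definition 2.1, it suffices to test the affinoid opens of $X$ together with its geometric points.
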